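\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trdeg}{\operatorname{trdeg}}
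\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dlog}{\operatorname{dlog}}

\title{Laminations and regular functions on the representation variety of a surface in $\SU(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Si$ be a compact oriented surface of negative Euler characteristic, possibly closed. For every $n$ we construct a basis of the trace functions on $\Hom(\pi_1(\Si),\mathrm U(n))/\mathrm U(n)$ which is permuted by the mapping class group. It descends to $\SU(n)$, up to signs when $n$ is even. For $n=2$ and $\Si$ closed it gives the multicurve basis of Charles and March\'e, in its Chebyshev form. The coefficients of a trace function are Euler characteristics of varieties of lattices in generic local systems over $\C((t))$.
\end{abstract}

\section{Introduction}

A compact connected oriented surface $\Si$ with fundamental group $\pi$ and a matrix group $G$ give rise to the representation space $\Hom(\pi,G)/G$. The functions $\rho\mapsto\tr\rho(\ga)$ generate an algebra $\cT(\pi,G)$, whose elements are called trace functions. Throughout, $\chi(\Si)<0$. For $G=\SU(2)$ or $\SL_2(\C)$, Charles and March\'e \cite{CM} proved that the multicurves of $\Si$ give a basis of $\cT(\pi,G)$. No auxiliary choice enters this basis, so the mapping class group permutes it.

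This article constructs a basis with the same property in every rank. The main case is that of a closed surface, where to our knowledge no invariant basis was known for $\SL_n$ with $n\ge4$.

In \cite{CM} the coefficient of a multicurve is detected by Fourier analysis. We use a different device. A multicurve is dual to an action of $\pi$ on a tree, and we replace it by a sufficiently generic representation of $\pi$ in $\GL_n(\C((t)))$. Such a representation defines a linear form on trace functions, by counting lattices with the Euler characteristic. These forms involve no choices. We prove that they are the coordinates in a basis by cutting the surface, first along arcs and then along a separating curve.

Section \ref{sec:states} constructs the linear forms. Section \ref{sec:lam} defines genericity and treats surfaces with boundary. Section \ref{sec:coord} studies the monodromy along a boundary circle. Section \ref{sec:cons} treats closed surfaces and deduces the remaining results. Section \ref{sec:char} contains the invariant theory that we need.

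\subsection{Results}\label{sec:results}

Fix $n\ge2$. Set $K=\C((t))$, $\cO=\C[[t]]$ and
$$\cH=\{g\in\GL_n(K):\det g\in t^\Z\}.$$
A \emph{lattice} is a free $\cO$-submodule of rank $n$ of $K^n$.

Assume first that $\Si$ is closed. A \emph{diagram} $\Ga$ is a family of oriented immersed curves with only transverse double points. The product of the traces along its components is a trace function $F_\Ga$.

Let $\rho:\pi\to\cH$ be absolutely irreducible. A \emph{state} of $\Ga$ is a flat family of lattices in the local system $\rho$ over $\Si\setminus\Ga$, such that the lattice on the left of each strand is a sublattice of colength one of the lattice on its right. At a double point, let $L$ be the lattice on the right of both strands, $L'$ the one on the left of both, and $N,N'$ the other two. With $[\,\cdot\,]$ equal to $1$ or $0$ according to whether the condition holds, put
\begin{equation}\label{eq:state}
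c_\rho(\Ga)=\int_{\text{states}/t^\Z}\ \prod_{\text{double points}}\bigl([N=N']-[tL\subset L']\bigr)\,d\chi .
\end{equation}
The integral is that of a constructible function against the Euler characteristic.

The derivations of $\C$ act on $K$ coefficientwise. Applied to $\rho$, they produce a $\C$-subspace of $H^1(\pi,\mathfrak{sl}_n(K))$. We call $\rho$ \emph{generic} if this subspace has the size of a lattice of volume one for the Reidemeister volume form (Section \ref{sec:delta}). A \emph{lamination} is a generic representation up to conjugation and up to $\Aut(\C/\Qb)$. Let $\cL(\Si)$ be the set of laminations. The mapping class group acts on it, and $c_\rho$ depends only on the lamination of $\rho$. When $\Si$ has boundary, the definitions are similar, with an invariant lattice prescribed along each boundary component (Section \ref{sec:bordered}).

\begin{theo}\label{main}
Let $G$ be $\GL_n(\C)$ or $\mathrm U(n)$. For each $p\in\cL(\Si)$, the rule $F_\Ga\mapsto c_p(\Ga)$ defines a linear form $c_p$ on $\cT(\pi,G)$. There is a unique basis $(\theta_p)_{p\in\cL(\Si)}$ of $\cT(\pi,G)$ such that every trace function is the finite sum
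$$F=\sum_p c_p(F)\,\theta_p .$$
An orientation preserving homeomorphism $\varphi$ of $\Si$ sends $\theta_p$ to $\theta_{\varphi(p)}$. Every product of traces has integer coefficients in this basis.
\end{theo}

\begin{theo}\label{special}
Let $G$ be $\SL_n(\C)$ or $\SU(n)$. The group $H_1(\Si,\Z)$ acts freely on $\cL(\Si)$. The $\theta_p$ in one orbit have the same restriction to $\Hom(\pi,G)$ if $n$ is odd, and the same up to sign if $n$ is even. Taking one from each orbit gives a basis of $\cT(\pi,G)$.

If $n=2$ and $\Si$ is closed, this basis consists, up to signs, of the functions $\prod_i\tr\rho(\ga_i^{k_i})$, where the $\ga_i$ are disjoint, pairwise non-isotopic essential simple curves and $k_i\ge1$.
\end{theo}

The last family is related to the multicurves $\prod_i(\tr\rho(\ga_i))^{k_i}$ by a unitriangular matrix. We thus recover the theorem of \cite{CM} for closed surfaces, without using it.

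Dehn coordinates and geometric intersection numbers also have analogues. For a curve $\ga$, let $\nu_\ga(p)$ be the decreasing list of the valuations of the eigenvalues of $\rho(\ga)$, where $\rho$ represents $p$.

\begin{theo}\label{inter}
Let $\Si$ be closed of genus $g$ and let $\ga$ be an essential separating simple curve.
\begin{enumerate}
\item Coordinates adapted to $\ga$ identify $\cL(\Si)$ with the quotient of $\Z^{2g}\times\Z^{(2g-2)(n^2-1)}$ by an action of the symmetric group $\mathfrak S_n$.
\item Let $\la$ be a dominant weight of $\GL_n$. The functions obtained by contracting tensors defined on the two sides of $\ga$ along an irreducible representation of highest weight $\le\la$ span a subspace with basis $\{\theta_p:\nu_\ga(p)\le\la\}$.
\end{enumerate}
\end{theo}

\subsection{Earlier work and open questions}

The theorem of \cite{CM} completes work of Bullock \cite{Bu}; see also \cite{PS}. For $\SL_3$, non-elliptic webs give a basis on any surface \cite{SW}, and Sun and Wang \cite{SuW} recently gave them Dehn--Thurston coordinates on closed surfaces. For the disc there are rotation invariant web bases for $\SL_4$ \cite{GPPSS} and theta bases for all $n$ \cite{CHW}.

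For surfaces with boundary, Goncharov and Shen \cite{GS1} indexed a basis by the top components of a space of lattice configurations. That basis depends on a triangulation. With \cite{GHKK}, they later obtained equivariant theta bases for cluster varieties of punctured surfaces \cite[Theorem 1.4]{GS2}. These methods need punctures or boundary. Canonical bases for closed surfaces were anticipated by Fock and Goncharov \cite[\S13]{FG}.

Several ideas below are borrowed. Defining a basis by the generic values of constructible functions is Lusztig's idea \cite{Lu}; see also \cite{Gi}. Euler characteristic state sums for planar webs appear in \cite{FKK}. The ladders in Lemma \ref{polygon} are those of \cite{Fo,We}. Our laminations on a surface with boundary are a form of the top components of \cite{GS1}, and our measure of genericity is an elementary version of the dimension used in motivic integration. The new points are the linear forms on a whole surface and the passage to closed surfaces.

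We do not treat reductive groups outside type A, nor the quantum deformation. We do not prove positivity of the structure constants, and we do not compare our basis with the theta basis when both exist.

\section{Lattices and state sums}\label{sec:states}

From now on $G=\GL_n(\C)$ and $V=\C^n$.

\subsection{Lattices}

A \emph{weight} is a weakly decreasing $\la\in\Z^n$. We write $V_\la$ for the irreducible representation, $\la^*$ for the weight of its dual, $\le$ for the dominance order, and
$$|\la|=\tfrac12\sum_{i<j}(\la_i-\la_j).$$
Only finitely many weights lie below a given one. Set $d(L,L')=\la$ if $L$ has a basis $(v_i)$ such that $(t^{\la_i}v_i)$ is a basis of $L'$. This distance satisfies the triangle inequality for $\le$. We use three known results.

\begin{itemize}
\item[(A)] \cite{MV,Ha}. Let $\Conf(\la_1,\dots,\la_m)$ be the variety of sequences $\cO^n=L_0,L_1,\dots,L_m=L_0$ with $d(L_{i-1},L_i)=\la_i$. Its dimension is at most $\sum|\la_i|$, and it has $\dim(\bigotimes V_{\la_i})^G$ components of that dimension. We call them top components.
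\item[(B)] \cite{KV}. Let $a\in\GL_n(K)$, and let its \emph{Newton point} $\nu$ be the decreasing list of the valuations of its eigenvalues. Then $d(L,aL)\ge\nu$. In case of equality, $L$ splits along the decomposition of $K^n$ by these valuations.
\item[(C)] \cite{BC,Ch}. Let $a\in\SL_n(K)$ have distinct eigenvalues $z_i\in\overline K$, and put $\Delta=\prod_{i<j}(z_i-z_j)$. The lattices with $d(L,aL)=\la$ form a variety, locally of finite type, of dimension at most $|\la|+\val\Delta$.
\end{itemize}

Suppose that $a\in\SL_n(K)$ has eigenvalues in $K$ with distinct leading coefficients. Then $\val\Delta=-|\nu|$. By (B), $d(L,aL)=\nu$ if and only if $L$ has a basis of eigenvectors. These lattices form the \emph{apartment} of $a$.

A \emph{word} $u$ is a sequence of letters $k\in\{-n,\dots,n\}$. For $k\ge0$ put $V(k)=\Lambda^kV$ and $V(-k)=V(k)^*$. Let $V(u)$ be the tensor product of the $V(k)$, and $\la(u)$ the sum of their highest weights. Then $V(u)$ contains $V_{\la(u)}$ once, and its other constituents are lower. We write $\bar u$ for $u$ reversed and negated. For each weight $\la$ we fix a word $u_\la$ with $\la(u_\la)=\la$.

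A step of type $k\ge0$ is a pair $L\supset L'\supset tL$ with $\dim L/L'=k$; a step of type $-k$ is its reverse. This defines \emph{paths} of type $u$. If there is such a path from $L$ to $L'$, then $d(L,L')\le\la(u)$. If $d(L,L')=\la(u)$, there is exactly one.

\subsection{Generalized trace functions}

Let $S$ be a compact connected oriented surface with a finite set $P\subset\partial S$ of marked points, meeting every boundary component. The components of $\partial S\setminus P$ are the \emph{boundary edges}. Let $u=(u_b)$ be a word on each of them.

We denote by $\cT(S,u)$ the space of regular, isomorphism invariant rules which assign to a flat $G$-bundle a vector in $\bigotimes_bV(u_b)$, each factor being taken in the fibre over its edge. Replacing each $V(u_b)$ by $V_{\la(u_b)}$ defines a direct summand $\cT^\circ(S,u)$. If all words are empty, both spaces are $\cT(\pi_1S,G)$.

Diagrams may now have endpoints on the boundary edges. An outgoing end carries the letter $1$ and an incoming end the letter $-1$. Taking parallel transport along arcs and traces along closed components gives $F_\Ga\in\cT(S,u)$.

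A \emph{point} $x$ of $S$ is a local system with structure group $\cH$, together with a lattice at each marked point. Each arc $e$ joining marked points then has a weight $d_x(e)$, the distance between the lattices at its ends. If $S$ is closed we require $x$ to be absolutely irreducible.

Suppose $\partial S\neq\emptyset$, and let $\ell$ be a choice of a path of type $u_b$ along each boundary edge. Define $c(x,\ell;\Ga)$ by formula \eqref{eq:state}, integrating over the states which restrict to $\ell$, with no quotient by $t^\Z$.

The states form a variety of finite type. With boundary, all their lattices lie at bounded distance from the given ones. In the closed case, a state provides a lattice moved a bounded distance by each generator of $\pi$. Since $\rho(\pi)$ spans the matrix algebra, such lattices form a bounded family modulo $t^\Z$.

Suppose that $S$ is obtained from $S'$, possibly disconnected, by gluing pairs of edges carrying words $v$ and $\bar v$. Contraction gives a map $F\mapsto F^\natural$. We write $F*F'$ for $(F\otimes F')^\natural$.

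\subsection{The basic computation}

\begin{prop}\label{forms}
There are linear forms $c(x,\ell;\cdot)$ on $\cT(S,u)$, for all words, with $c(x,\ell;F_\Ga)=c(x,\ell;\Ga)$ and with the following properties.
\begin{enumerate}
\item Gluing:
\begin{equation}\label{eq:glue}
c(x,\ell;F^\natural)=\int c(x',\ell\cup\ell';F)\,d\chi .
\end{equation}
Here $x'$ runs over the choices of lattices at the marked points of $S'$ which become interior (modulo $t^\Z$ if $S$ is closed), and $\ell'$ over the paths along the glued edges.
\item The product $\Lambda^kV\otimes\Lambda^lV\to\Lambda^{k+l}V$ and the coproduct in the other direction, viewed as elements attached to a triangle, take the value $1$ on every chain $L\supset L'\supset L''\supset tL$ of the right colengths.
\end{enumerate}
\end{prop}

\begin{proof}
First take the letters $\pm1$. By Lemma \ref{presentation}, we must check invariance under the Reidemeister moves, the value of a small circle, and the vanishing of the antisymmetrizer on $n+1$ strands. By Fubini's theorem these checks are local.

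A transversal to $k$ parallel strands carries a chain $L_0\supset\dots\supset L_k$. A diagram in a rectangle gives a kernel on pairs of chains $(L_i),(L'_i)$ with the same ends, and stacking is convolution. Let $E_i$ be the kernel equal to $1$ when the chains agree except possibly at $i$ and $tL_{i-1}\subset L_{i+1}$, and to $0$ otherwise. A crossing is $\sigma_i=1-E_i$. Since $\chi(\mathbb P^1)=2$, we have $E_i^2=2E_i$, so $\sigma_i^2=1$.

Let $I_k=[tL_0\subset L_k]$, and let $I_{k-1}$ act on the first $k-1$ strands. We claim that
\begin{equation}\label{eq:rec}
I_{k-1}E_{k-1}I_{k-1}=(k-2)!\,\bigl(I_k+(k-2)I_{k-1}\bigr).
\end{equation}
The left side vanishes unless $tL_0\subset L_{k-1}\cap L'_{k-1}$. It then counts the lattices $N\subset L_0$ containing $L_{k-1}$ and $L'_{k-1}$ with colength one and satisfying $tN\subset L_k$, together with a complete flag in $L_0/N$. The flags contribute $(k-2)!$. If $L_{k-1}\ne L'_{k-1}$, their intersection is $L_k$ and $N$ is their sum. If $L_{k-1}=L'_{k-1}$, then $N/L_{k-1}$ is a line in the kernel of $t:L_0/L_{k-1}\to L_{k-1}/L_k$. This kernel has dimension $k-1$ if $tL_0\subset L_k$, and $k-2$ otherwise. The claim follows.

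For $k=3$ we get $E_1E_2E_1-E_1=I_3$, and dually $E_2E_1E_2-E_2=I_3$. This gives the braid relation. The antisymmetrizers $\sum\operatorname{sgn}(w)w$ also satisfy the recursion \eqref{eq:rec}, so they are the $I_k$. Finally $I_{n+1}=0$, because $\dim L_0/tL_0=n$.

A small circle contributes $\chi(\mathbb P^{n-1})=n$, and a curl contributes $\chi(\mathbb P^{n-1})-\chi(\mathbb P^{n-2})=1$.

It remains to treat a bigon with oppositely oriented sides. Up to duality, the outer lattices are $N,N'\subset L,\tilde L$, and the inner one is $L'\subset N\cap N'$. If $N\ne N'$, then $L=\tilde L=N+N'$ and $L'=N\cap N'$, and the weight is $(-1)^2=1$. If $N=N'$, we count the hyperplanes of $N/tN$ containing neither of the lines $tL/tN$ and $t\tilde L/tN$. The result is $1$ if $L=\tilde L$, and $n-2(n-1)+(n-2)=0$ otherwise. In all cases we get $[L=\tilde L]$, as required.

The forms are thus defined for the letters $\pm1$, and \eqref{eq:glue} is Fubini's theorem. For other letters, embed $\Lambda^kV$ in $V^{\otimes k}$ by $v_1\wedge\dots\wedge v_k\mapsto\sum\operatorname{sgn}(w)\,v_{w(1)}\otimes\dots\otimes v_{w(k)}$, and likewise for $V^*$. Since the antisymmetrizer is $I_k$, the value of an antisymmetric element vanishes on a chain of $k$ unit steps unless the chain refines a step of type $k$. It then depends only on that step. This defines $c(x,\ell;\cdot)$. The factor $k!$ by which the embedding multiplies the pairing is the Euler characteristic of the variety of refinements, so \eqref{eq:glue} persists. The product and coproduct are both represented by the antisymmetrizer on $k+l$ strands, which proves the second assertion.
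\end{proof}

We say that $x$ has \emph{weight $u$} if $d_x(b)=\la(u_b)$ for every boundary edge. Then $\ell$ is unique, and we write $c_x(F)$. This form vanishes on the natural complement of $\cT^\circ(S,u)$. Indeed a lower constituent $V_\mu$ of $V(u_b)$ factors through $V(u_\mu)$, and there is no path of type $u_\mu$ along $b$.

\section{Laminations}\label{sec:lam}

\subsection{Measuring genericity}\label{sec:delta}

Consider a finite dimensional $K$-vector space with a volume form, a lattice $\Lambda$ of volume one in it, and a $\C$-subspace $U$ contained in some lattice. The \emph{index} of $U$ is
$$\dim_\C U/(U\cap\Lambda)-\dim_\C\Lambda/(U\cap\Lambda)\in\Z\cup\{-\infty\}.$$
It does not depend on $\Lambda$, and it is additive in exact sequences. Multiplying the volume form by $f$ subtracts $\val f$ from it.

Let $\kk\subset\C$ be a countable field containing $\Qb$. For a tuple $x$ of series or lattices, $\kk(x)$ denotes the field generated by its coefficients or coordinates. For $x\in\cH^r$, let $\delta(x/\kk)$ be the index of
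$$\bigl\{\bigl((Dx_i)x_i^{-1}\bigr)_i : D\text{ a derivation of }\C\text{ over }\kk\bigr\}\subset\mathfrak{sl}_n(K)^r .$$
For a tuple of lattices, $\delta$ means the transcendence degree. We omit $\kk$ when it is $\Qb$. Since transcendence degree is the rank of the space of derivations, the following properties hold.
\begin{itemize}
\item[(a)] $\delta(x,x'/\kk)=\delta(x/\kk)+\delta(x'/\kk(x))$.
\item[(b)] If $\delta(x)$ is finite, $x$ lies in no proper subvariety, defined over $\Qb(t)$, of the variety of tuples with the same determinants. Otherwise all the $Dx$ would lie in a proper $K$-subspace.
\item[(c)] Let $d(L,L')=\la$. The stabilizer of the pair in $\cH$ is a projective limit of connected algebraic groups, and its Lie algebra has index $-2|\la|$. If $x$ lies in a coset of it defined over an algebraically closed $\kk$, then $\delta(x/\kk)\le-2|\la|$. Equality holds exactly for the generic points of the coset, which are all conjugate under $\Aut(\C/\kk)$.
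\end{itemize}

Call $w\in(K^\times)^N$ \emph{free} over $\kk$ if the coefficients of the series $t^{-\val w_i}w_i$ are algebraically independent over $\kk$. Equivalently, the vectors $(Dw_i/w_i)_i$ fill $\cO^N$. Free tuples with the same valuations are conjugate under $\Aut(\C/\kk)$.

For $\Si$ closed and $\rho:\pi\to\cH$ absolutely irreducible, the twisted cochain complex with coefficients in $\mathfrak{sl}_n(K)$ has cohomology only in degree one. Its Reidemeister torsion is a volume form on $H^1$, defined up to sign and invariant under homeomorphisms. We let $\delta(\rho)$ be the index of the space of classes of the cocycles $(D\rho)\rho^{-1}$. Then \emph{generic} means $\delta(\rho)=0$.

\subsection{Surfaces with boundary}\label{sec:bordered}

Let $\partial S\neq\emptyset$. A \emph{framing} of a point $x$ is a basis of each of its lattices, compatible with the structure group. Framed points are the homomorphisms from the free groupoid $\pi_1(S,P)$ to $\cH$. Their $\delta$ is independent of the choice of free generators, since changing generators preserves volume. We define $\delta(x)$ using a framing generic over $x$.

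Choose disjoint arcs $e$ with ends in $P$ which cut $S$ into a polygon. A framed point determines a configuration of lattices at the vertices of this polygon. Its sides have weights $\la_b=d_x(b)$, $\la_e=d_x(e)$ and $\la_e^*$.

\begin{lem}\label{bound}
One has $\delta(x)\le\sum_b|\la_b|$. Up to isomorphism and $\Aut(\C/\Qb)$, the points with given weights $\la_b,\la_e$ for which equality holds correspond bijectively to the top components of the variety $\Conf$ of the polygon.
\end{lem}

\begin{proof}
Base the polygon at a marked point $p_0$. The groupoid is free on the side pairings $h_e$ and on one path $g_p$ from $p_0$ to each other marked point. Fix a configuration $y$. The framed points inducing $y$ are obtained by choosing each $h_e$ in a coset of the stabilizer of a side, and each $g_p$ in a coset of $\SL_n(\cO)$. By (a), (c) and (A),
$$\delta(x)\le\trdeg\Qb(y)-2\sum_e|\la_e|\le\sum_b|\la_b| .$$
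Equality means that $y$ is generic in a top component and that the $h_e,g_p$ are generic over $y$. For each top component these conditions define one orbit of $\Aut(\C/\Qb)$. Changing the framing does not change the component, because $\SL_n(\cO)$ is connected.
\end{proof}

We call $x$ \emph{generic} if $\delta(x)=\sum_b|\la_b|$. A \emph{lamination} is a generic point up to isomorphism and $\Aut(\C/\Qb)$, and $\cL(S,u)$ is the set of laminations of weight $u$. This definition does not involve the arcs. Conjugate varieties have the same Euler characteristic, so $c_x$ depends only on the lamination. For a surface $\Si$ with boundary, $\cL(\Si)$ is the set obtained with one marked point on each boundary component and empty words.

\begin{lem}\label{polygon}
If $S$ is a disc, $F\mapsto(c_x(F))_x$ is an isomorphism from $\cT^\circ(S,u)$ onto $\C^{\cL(S,u)}$.
\end{lem}

\begin{proof}
By (A) the dimensions agree, so we prove surjectivity. Subdivide the edges so that each carries one letter. Since paths are unique and $|\cdot|$ is additive, distinct laminations give distinct laminations of the subdivided disc. The forms $c_x$ factor through $\cT^\circ(S,u)$, so it suffices to treat the subdivided disc.

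For a configuration $L_0,\dots,L_m=L_0$, put $\mu_i=d(L_0,L_i)$. The configurations with a given sequence $\mu$ form an irreducible variety. Indeed, once $L_{i-1}$ is chosen, $L_i$ ranges over one orbit of a parabolic subgroup in a Grassmannian. Distinct laminations therefore have distinct sequences. It is enough to construct, for each sequence $\mu$ that occurs, an element $F_\mu$ such that $c_x(F_\mu)=0$ unless $d(L_0,L_i)\le\mu_i$ for all $i$, and $c_x(F_\mu)=1$ if all these are equalities.

Take $r$ large. To a lattice $L$ with $d(L_0,L)=\mu_i$, attach the path
$$L_0\subset t^{-1}L_0\subset\dots\subset t^{-r}L_0=N_0\supset N_1\supset\dots\supset N_{2r}=L,\qquad N_j=L+t^{j-r}L_0 .$$
Its type $v_i$ depends only on $\mu_i$, and $\la(v_i)=\mu_i$.

If $L\supset L'\supset tL$, the chains of $L$ and $L'$ satisfy $tN_j\subset N'_{j+1}$. The strip between them is thus divided into triangles
$$N_j\supset N_{j+1}\supset N'_{j+1},\qquad N_j\supset N'_j\supset N'_{j+1},$$
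of the kind in Proposition \ref{forms}(2). Glue the corresponding products and coproducts. The strip has no interior vertex, so we obtain an element of value $1$ on these paths. For a negative letter, exchange $L$ and $L'$.

Glue these strips along the words $v_1,\dots,v_{m-1}$. The words $v_0$ and $v_m$ consist of $r$ letters $-n$, then $r$ letters $n$, then zeros; close them with the evident pairings. By \eqref{eq:glue}, the result $F_\mu$ has the required properties.
\end{proof}

\begin{theo}\label{bordered}
If $\partial S\ne\emptyset$, then $F\mapsto(c_x(F))_x$ is an isomorphism from $\cT^\circ(S,u)$ onto the finitely supported functions on $\cL(S,u)$.
\end{theo}

\begin{proof}
By the Peter--Weyl theorem, $\cT^\circ(S,u)$ is the direct sum, over all families $(\la_e)$, of the spaces $\cT^\circ$ of the polygon whose paired sides carry $u_{\la_e}$ and $\bar u_{\la_e}$. Let $F$ belong to one summand. By \eqref{eq:glue}, $c_x(F^\natural)=0$ unless $d_x(e)\le\la_e$ for all $e$. If all these are equalities, $c_x(F^\natural)$ is the value of $F$ on the configuration of $x$. By Lemmas \ref{bound} and \ref{polygon}, the map is block triangular with invertible finite diagonal blocks. Each block has only finitely many others below it, so the map is bijective.
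\end{proof}

We write $\theta_x\in\cT^\circ(S,u)$ for the element corresponding to the indicator function of $x$. This proves Theorem \ref{main} when $\Si$ has boundary.

\section{Coordinates and torus actions}\label{sec:coord}

In this section $S$ has genus $g\ge1$, one boundary component and one marked point. A point is a pair $(\rho,L)$. We write $a\in\SL_n(K)$ for the boundary monodromy and $m=\val\det\rho\in\Z^{2g}$.

\subsection{A toric chart}

Let $\rho$ be absolutely irreducible. Define $\delta[\rho]$ as the index of the space of classes of the $(D\rho)\rho^{-1}$ in $H^1=\mathfrak{sl}_n(K)^{2g}/\mathfrak{sl}_n(K)$, with the quotient volume form.

Let $\kk$ be the algebraic closure of the field generated by the coefficients of the traces of $\rho$. Since $\kk((t))$ has trivial Brauer group, we may conjugate $\rho$ so that it is defined over $\kk((t))$. The derivations acting trivially on the class of $\rho$ are those over $\kk$. By additivity of the index,
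\begin{equation}\label{eq:split}
\delta(\rho,L)=\delta[\rho]+\trdeg_\kk\kk(L).
\end{equation}

We use the following facts from \cite[\S9]{FG}. Choose an ideal triangulation of the interior of $S$, and consider $\PGL_n$-local systems with a flag invariant under the boundary monodromy. Those for which the three flags of each triangle are in general position form an open substack, isomorphic to a torus $\mathbb X$ with coordinates $X_j$. The local system is given by explicit matrices over $\mathbb X$. The boundary monodromy is triangular, and the ratios of consecutive diagonal entries are non-constant monomials with positive coefficient. When all $X_j$ are positive, the entries next to the diagonal do not vanish.

Let $R=G^{2g}$ be the variety of representations, and $\tilde R$ the scheme of pairs formed by a representation and an $a$-invariant flag.

\begin{prop}\label{chart}
There is an open subset $\PGL_n\times\TT$ of $\tilde R$, dominating $R$, where $\TT$ is a torus over $\Qb$ isogenous to $\mathbb X\times(\C^*)^{2g}$. It has coordinates $(\xi,z,y)$, where $\xi$ lists the determinants of the generators and $z$ lists the first $n-1$ eigenvalues of $a$ in the order of the flag. The quotient of the Haar form of $R$ by that of $\PGL_n$ is a constant multiple of
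$$\Delta\;\dlog\xi\wedge\dlog z\wedge\dlog y .$$
\end{prop}

\begin{proof}
Since $G\to\PGL_n\times\C^*$ is an isogeny, the preimage of $\mathbb X$ in $\tilde R$ is $\PGL_n\times\TT$, with $\TT$ a finite \'etale cover of $\mathbb X\times(\C^*)^{2g}$. The eigenvalues are generically distinct on each component, so each component dominates $R$.

The fibre square of the boundary monodromy map $\SL_n^{2g}\to\SL_n$ is the representation variety of a closed surface of genus $2g$, which is irreducible \cite{RBC}. Hence this map has geometrically irreducible generic fibre. The same then holds for $(\xi,z):\TT\to(\C^*)^{2g+n-1}$. In particular $\TT$ is connected, so it is a torus. The functions $\xi,z$ are units, hence monomials up to constants. As their generic fibre is irreducible, they are part of a coordinate system.

The scheme $\tilde R$ is the zero locus of a section of the tangent bundle of the flag variety, pulled back to the product with $R$. The derivative of this section along the flag variety has determinant $\Delta$, up to a unit. So the Jacobian of $\PGL_n\times\TT\to R$ is $\Delta$ times a unit, and the volume formula holds up to a monomial factor $w$.

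Take $\xi=t^m$ and $(z,y)$ free, with arbitrary $m$ and arbitrary valuations. Then $\delta[\rho]=-\val\Delta-\val w=|\nu|-\val w$. For $L$ in the apartment of $a$, Lemma \ref{bound} and \eqref{eq:split} give $\delta[\rho]\le|\nu|$. Thus $\val w\ge0$ for all choices, and $w$ is constant.
\end{proof}

We call $\rho$ \emph{generic} if the eigenvalues of $a$ lie in $K$ and $(z,y)$ is free. The next lemma shows that this is independent of the order of the eigenvalues.

\begin{lem}\label{generic}
One has $\delta[\rho]\le-\val\Delta$, with equality if and only if $\rho$ is generic. A point $(\rho,L)$ with $d(L,aL)=\la$ is generic if and only if $\rho$ is generic and $\trdeg_\kk\kk(L)=|\la|-|\nu|$, where $\nu$ is the Newton point of $a$.
\end{lem}

\begin{proof}
We may assume that $\delta[\rho]$ is finite. By (b), $\rho$ then lies in the chart, with coordinates $w=(z,y)$ in the field of Puiseux series. For every derivation, the series $Dw_i/w_i$ have non-negative valuation. Proposition \ref{chart} gives the inequality.

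In case of equality, the vectors $(Dw_i/w_i)_i$ generate the full standard lattice over the valuation ring of the Puiseux field. The leading coefficients of the $w_i$ are then algebraically independent. In particular the ratio of the leading coefficients of two different eigenvalues is transcendental. A Galois conjugate of an eigenvalue is an eigenvalue with the same leading coefficient up to a root of unity. So all eigenvalues lie in $K$, and so do all the $w_i$. Equality now says that $w$ is free. The converse is clear.

The second assertion follows from \eqref{eq:split}, since $\trdeg_\kk\kk(L)\le|\la|+\val\Delta$ by (C).
\end{proof}

\subsection{Origins}

The representations for which $a$ is diagonal form a torsor over $\TT\setminus\{\Delta=0\}$ under the diagonal torus modulo scalars. This torsor is trivial, because the base has trivial Picard group. We obtain further coordinates $\tau_1,\dots,\tau_{n-1}$. Conjugation by $\diag(h_i)$ multiplies $\tau_i$ by $h_i/h_{i+1}$ and fixes the other coordinates.

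A \emph{diagonal point} is a representation in $\cH$ with $a$ diagonal and $(z,y,\tau)$ free. Its \emph{class} is $(m,\val z,\val y,\val\tau)$, and it determines the point up to $\Aut(\C/\Qb)$. Permuting the basis, with a sign to keep determinant one, gives an action of $\mathfrak S_n$ on classes.

If $\rho$ is generic and $L$ lies in the apartment of $a$, then $(\rho,L)$ is generic by Lemma \ref{generic}. A generic eigenbasis of $L$ turns $\rho$ into a diagonal point. So laminations of this kind correspond to $\mathfrak S_n$-orbits of classes. Moving $L$ in the apartment translates $\val\tau$, and $\Z^n/\Z(1,\dots,1)$ acts simply transitively on its values.

Order the eigenvalues so that their valuations form the weight $\nu$, and let $W_\nu\subset\mathfrak S_n$ be the stabilizer of $\nu$.

\begin{lem}\label{origin}
The group $W_\nu$ fixes $(m,\nu,\val y)$. Each value of this triple has a class fixed by $W_\nu$.
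\end{lem}

\begin{proof}
Let $s$ be the transposition $(i,i+1)$, with $\nu_i=\nu_{i+1}$. It acts birationally on $\mathbb X$ by changing the flag. For the first assertion it suffices to show that $s$ preserves the $\val X_j$.

The map $s$ is given by subtraction-free rational functions. To see this, pass to a double cover of $S$, which has two boundary components. There the Weyl groups act by cluster transformations \cite[Theorem 1.2]{GS2}. Apply $s$ at both components and restrict to coordinates pulled back from $S$.

It follows that the valuations of the $s^*X_j$ are the same at our diagonal point and at any point $X_j=\alpha_jt^{\val X_j}$ with $\alpha_j>0$, since no cancellation occurs at either. As $\nu_i=\nu_{i+1}$, we can choose the $\alpha_j$ so that $z_i=z_{i+1}$. Consider the plane which is the quotient of the subspaces of dimensions $i+1$ and $i-1$ of the flag. The map $s$ replaces the distinguished line of this plane by the image of $a-z_i$. At the chosen positive point, $a$ acts on the plane by a non-trivial Jordan block. So $s$ is regular there and fixes the point. This proves the first assertion.

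Thus $s$ acts on $\val\tau\in\Z^n/\Z(1,\dots,1)$ by an affine involution $\kappa\mapsto s\kappa+\beta$, with $\beta+s\beta=0$. If $n\ge3$, this forces $\beta$ to be an integer multiple of $e_i-e_{i+1}$. Then $s$ fixes a hyperplane $\kappa_i-\kappa_{i+1}=r_i$ with $r_i\in\Z$. These hyperplanes have a common integral point, which is fixed by $W_\nu$.

Let $n=2$, so that $\nu=0$. If $s$ has no fixed class, it exchanges the classes of two adjacent vertices $L,L'$ of the apartment, in the tree of lattices up to scaling. Then $d(L,\rho(\ga)L)=d(L',\rho(\ga)L')$ for every $\ga$. Hence each $\rho(\ga)$ either preserves the edge $[L,L']$ or translates along an axis containing it.

If all $\rho(\ga)$ preserve the edge, the generators lie in cosets of its pointwise stabilizer in $\SL_2(K)$, whose Lie algebra has index $-1$. By (a), $\delta(\rho,L)\le1-2g<0$, contradicting genericity. Otherwise some $\rho(\ga)$ is a translation. Applying the same alternative to its conjugates shows that the whole orbit of the edge lies on its axis. So $\rho$ preserves this axis, hence a pair of lines in $K^2$. This contradicts (b).
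\end{proof}

Choose one fixed class for each triple $(m,\nu,\val y)$, and call the corresponding laminations \emph{origins}. For every generic $\rho$ there is a lattice $L_0$ in the apartment, unique up to $t^\Z$, such that $(\rho,L_0)$ is an origin. To an origin $o$ with Newton point $\nu$ we attach $\theta_o\in\cT^\circ(S,u_\nu)$.

\subsection{Factorization through the apartment}

Let $A$ be an annulus with one marked point on each boundary circle. Fix an identification of $S\cup A$ with $S$.

\begin{prop}\label{factor}
Let $F\in\cT^\circ(S,u)$ and $\la=\la(u)$. Then $F$ is a sum of elements $\theta_o*F'$, where $o$ is an origin with Newton point $\nu\le\la$ and $F'\in\cT^\circ(A;\bar u_\nu,u)$. If $c_x(F)=0$ for all laminations $x$ with Newton point $\la$, only origins with $\nu<\la$ are needed.
\end{prop}

\begin{proof}
Let $x=(\rho,L)$ be generic of weight $u$, with Newton point $\nu$. For any $L_0$ in the apartment, the point $\eta=(a,L_0,L)$ of $A$ is generic. Indeed, in a generic basis of $L_0$ we have $a=h\diag(z)h^{-1}$ with $h$ generic in $\SL_n(\cO)$ and $z$ free. Differentiating gives
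$$\delta(a)=-\sum_{i\ne j}\val(1-z_i/z_j)=2|\nu| .$$
By Lemma \ref{generic}, $L$ has transcendence degree at least $|\la|-|\nu|$ over $a$. So $\delta(\eta)\ge|\la|+|\nu|$, which is the maximum allowed by Lemma \ref{bound}.

Choose $L_0$ so that $o=(\rho,L_0)$ is an origin, and put $B_x=\theta_o*\theta_\eta$. Let $x'=(\rho',L')$ be generic of weight $u$, with Newton point $\nu'$. By \eqref{eq:glue} and (B), $c_{x'}(B_x)=0$ unless $\nu'\le\nu$. If $\nu'=\nu$, then $c_{x'}(B_x)$ is the number of lattices $L_0'$ in the apartment of $a'$ such that $(\rho',L'_0)$ represents $o$ and $(a',L_0',L')$ represents $\eta$. There is at most one such lattice: the first condition determines it up to $t^\Z$, and the second fixes its scale. There is one if $x'=x$.

Conversely, suppose that there is one. After an isomorphism and an automorphism of $\C$, we may assume $(a',L'_0,L')=(a,L_0,L)$. Take an eigenbasis of $L_0$, ordered by $\nu$ and generic over all the data. Then $\rho$ and $\rho'$ are diagonal points with the same $z$. They have the same class, because the class of an origin is fixed by $W_\nu$.

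In this basis $L$ has transcendence degree $|\la|-|\nu|$ over $\Qb(z,y,\tau)$, by Lemma \ref{generic}. By (C), its transcendence degree over $\Qb(z)$ is no larger. Hence $(y,\tau)$ is free over $\Qb(z,L)$, and so is $(y',\tau')$. An automorphism of $\C$ fixing $z$ and $L$ therefore takes $\rho$ to $\rho'$. So $x$ and $x'$ are the same lamination.

By Theorem \ref{bordered}, we have shown that $B_x-\theta_x$ is a combination of $\theta_{x'}$ with smaller Newton point. So the $B_x$ form a basis of $\cT^\circ(S,u)$, and those with $\nu<\la$ span the same subspace as the $\theta_x$ with $\nu<\la$.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Closed surfaces}

Let $\Si=S_1\cup S_2$ be cut along an essential separating curve $\ga$, with one marked point on $\ga$. Write $\rho_1,\rho_2$ for the restrictions of $\rho$, and $a=\rho(\ga)$. When $a$ is diagonal, we have coordinates $(z,y^1,\tau^1)$ for $\rho_1$ and $(z^{-1},y^2,\tau^2)$ for $\rho_2$.

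\begin{lem}\label{closed}
A representation $\rho:\pi\to\cH$ is generic if and only if $a$ can be diagonalized over $K$ so that $(z,y^1,y^2,\tau^1/\tau^2)$ is free.
\end{lem}

\begin{proof}
Fix the determinants. The representation variety is the fibre product over $\SL_n$ of those of $S_1$ and $S_2$. The torsion volume is the product of their Haar forms, divided by the Haar form of $\SL_n$ and by that of the conjugating group $\PGL_n$.

Let $\omega$ be the invariant volume form on $G$ modulo its diagonal torus. Up to constants, Proposition \ref{chart} gives the form $\Delta\,\omega\wedge\dlog(z,y^i,\tau^i)$ for $S_i$. By Weyl's formula, the Haar form of $\SL_n$ is $\Delta^2\,\omega\wedge\dlog z$. The factors $\Delta$ cancel, and the torsion volume is a constant multiple of
$$\dlog(z,y^1,y^2,\tau^1/\tau^2).$$
The representation variety is irreducible \cite{RBC}, so any $\rho$ with $\delta(\rho)$ finite lies in this chart. The argument of Lemma \ref{generic} now applies unchanged.
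\end{proof}

The values of $m$ and the valuations of these $(2g-2)(n^2-1)$ coordinates are arbitrary. They determine the lamination, and are determined by it up to reordering the eigenvalues. This is the first part of Theorem \ref{inter}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{inter} for $\Si$ closed]
Let $p$ be a lamination represented by $\rho$, and put $\nu=\nu_\ga(p)$. For every $L$ in the apartment of $a$, both $(\rho_1,L)$ and $(\rho_2,L)$ are generic. In a generic eigenbasis of $L$, the tuple $(z,y^1,\tau^1,y^2,\tau^2)$ is free. So $p$ is determined by the classes of the two resulting diagonal points. Any two classes with opposite values of $\val z$ arise in this way.

\emph{Step 1: a triangular family.} Choose $L$ so that $o=(\rho_1,L)$ is an origin, and let $x=(\rho_2,L)$. The lamination $x$ determines the second class up to $W_\nu$, and $W_\nu$ fixes the first class. Therefore $p\mapsto(o,x)$ is a bijection onto the pairs formed by an origin of $S_1$ with Newton point $\nu$ and a lamination in $\cL(S_2,\bar u_\nu)$ with Newton point $\nu^*$. Put
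$$B_p=\theta_o*\theta_x\in\cT(\pi,G).$$
By \eqref{eq:glue} and (B), $c_q(B_p)=0$ unless $\nu_\ga(q)\le\nu$. If $\nu_\ga(q)=\nu$, the integral is a sum over the apartment modulo $t^\Z$, in which only the origin can contribute. It equals $1$ if $q=p$ and $0$ otherwise.

\emph{Step 2: finite support.} Fix a diagram $\Ga$ and suppose $c_\rho(\Ga)\ne0$ with $\rho$ generic. There is then a lattice $L$ whose displacement by each generator of $\pi$ is bounded in terms of $\Ga$. In particular $\nu$ is bounded. The projectors of $a$ are
$$\Pi_i=\prod_{j\ne i}\frac{a-z_j}{z_i-z_j},\qquad\text{and}\qquad\val(z_i-z_j)=\min(\nu_i,\nu_j).$$
So the lattice $L'=\bigoplus\Pi_iL$ of the apartment lies at bounded distance from $L$. The generic points $(\rho_i,L')$ then have bounded weights on the boundary and on fixed cutting arcs. By Lemma \ref{bound} they represent finitely many laminations, and hence finitely many classes. Thus only finitely many $p$ have $c_p(\Ga)\ne0$.

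\emph{Step 3: spanning.} Cut a diagram along $\ga$ and decompose the representation carried by $\ga$ into irreducibles. This shows that $\cT(\pi,G)$ is spanned by the elements $F_1*F_2$ with $F_1\in\cT^\circ(S_1,u_\la)$ and $F_2\in\cT^\circ(S_2,\bar u_\la)$. We show by induction on $\la$ that such an element is a combination of the $B_p$ with $\nu_\ga(p)\le\la$.

Apply Proposition \ref{factor} to $F_1$ and absorb the annulus into $S_2$. The terms with $\nu<\la$ are covered by induction, so we may assume that $F_1=\theta_o$ with $o$ an origin of Newton point $\la$. By Theorem \ref{bordered}, $F_2$ is a combination of elements $\theta_x$ with Newton point $\la^*$, plus an element $F_2'$ on which all these $c_x$ vanish. The former terms give elements $B_p$. By Proposition \ref{factor} for $S_2$, the element $F_2'$ factors through smaller weights. Absorbing the annulus into $S_1$, we conclude by induction.

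\emph{Conclusion.} By Step 2, $F\mapsto(c_p(F))_p$ takes values in the finitely supported functions on $\cL(\Si)$. By Step 1, the images of the $B_p$ form a basis of that space. By Step 3, the $B_p$ span $\cT(\pi,G)$. So the map is an isomorphism, which defines the $\theta_p$.

The definitions of $\cL(\Si)$ and $c_p$ do not involve $\ga$, so the basis is equivariant. The numbers \eqref{eq:state} are integers. Finally, the $B_p$ with $\nu_\ga(p)\le\la$ span the subspace of Theorem \ref{inter}(2) by Step 3, and they span the same space as the corresponding $\theta_p$ by Steps 1 and 2.
\end{proof}

\subsection{The special linear group}

A class $\alpha\in H_1(\Si,\Z)\simeq H^1(\Si,\partial\Si;\Z)$ acts on points by tensoring with the rank one local system $t^\alpha$. This preserves genericity. It adds $n\alpha$ to the class $m\in H^1(\Si,\partial\Si;\Z)$ given by the valuations of determinants, so the action on $\cL(\Si)$ is free.

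Let $\ga$ be an oriented simple curve. The function $\det\rho(\ga)$ is the loop $\ga$ labelled by $\Lambda^nV$, across which a lattice $L$ becomes $tL$. Consider the composite of a coproduct and a product
$$\Lambda^nV\otimes V\to V\otimes\Lambda^{n-1}V\otimes V\to V\otimes\Lambda^nV .$$
It equals $(-1)^{n-1}$ times the exchange of the factors, and it has value $1$ by Proposition \ref{forms}. So each crossing of the loop with a strand has weight $(-1)^{n-1}$. If a diagram admits a state, the number of these crossings is congruent to $m(\ga)$ modulo $2$. Consequently
$$c_p\bigl(F\cdot\det\rho(\ga)\bigr)=(-1)^{(n-1)m(\ga)}\,c_{p'}(F),$$
where $p'$ is the translate of $p$ by the class of $\ga$, with a fixed sign convention.

Multiplication by determinants therefore permutes the $\theta_p$ along the orbits, with signs only when $n$ is even. So $\cT(\pi,G)$ is a free module over the group algebra of $H_1(\Si,\Z)$, with one $\theta_p$ from each orbit as a basis. Setting all determinants equal to $1$ gives $\cT(\pi,\SL_n(\C))$ (Section \ref{sec:char}). This proves the first part of Theorem \ref{special}.

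\subsection{Multicurves}

Let $n=2$ and let $\Si$ be closed. For a multicurve $\Ga$ with $k_i$ parallel copies of $\ga_i$, orient the $\ga_i$ and put $T_\Ga=\prod_i\tr\rho(\ga_i^{k_i})$.

Let $\rho_0$ be a generic arc $\pi\to\SL_2(\cO)$ in the representation variety. The volume form is regular and non-zero at its reduction modulo $t$, so $\delta(\rho_0)=0$. This reduction is Zariski generic, and therefore shares two properties of Fuchsian representations. It is irreducible on non-abelian subgroups. Non-trivial elements have two distinct eigenlines, and non-commuting elements have none in common.

Let $\rho_\Ga$ be obtained by twisting $\rho_0$ along each $\ga_i$ by $\diag(t^{k_i},1)$ in an eigenbasis, the smaller lattice lying on the left. Twists preserve the symplectic form \cite{Go}, whose Liouville form is the torsion volume up to a constant \cite{Wi}. Hence $\rho_\Ga$ is generic. Since the eigenlines are distinct, the tree dual to $\Ga$, with edge lengths $k_i$, embeds equivariantly in the tree of lattices.

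We compute $c_\rho(T_{\Ga'})$ for $\rho=\rho_\Ga\otimes t^\alpha$. Remove an annulus around each curve $\ga'_j$ of $\Ga'$. In any state, each remaining piece carries a flat lattice. Its fundamental group therefore fixes a vertex of the dual tree. So every $\ga_i$ is among the $\ga'_j$, and the lattice on each piece is unique up to $t^\Z$, by irreducibility modulo $t$.

Across the annulus of $\ga'_j$, the two lattices lie in the apartment of $\rho(\ga'_j)$. They differ by $t^\kappa$ with $\kappa\in(k_j,0)+\Z(1,1)$, where $k_j=0$ if $\ga'_j$ is not in $\Ga$. The states of parallel loops in this annulus are paths in the apartment. So the annulus contributes the coefficient of $x^\kappa$ in $x_1^{k'_j}+x_2^{k'_j}$. It follows that $c_\rho(T_{\Ga'})$ equals $1$ if $\Ga'=\Ga$ and $\alpha=0$, and $0$ otherwise.

Now restrict to $\SL_2$. The coefficient of $T_{\Ga'}$ on the basis element given by the orbit of $\rho_\Ga$ is $\pm1$ if $\Ga'=\Ga$ and $0$ otherwise. The $T_\Ga$ span $\cT(\pi,\SL_2(\C))$, by the identity $\tr A\,\tr B=\tr AB+\tr AB^{-1}$. So there are no other orbits, and the $T_\Ga$ are the basis elements up to sign. This completes the proof of Theorem \ref{special}.

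\section{On the character variety}\label{sec:char}

For a closed surface of genus at least two, the scheme $\Hom(\pi,\GL_n)$ is reduced and irreducible \cite{Si}, and $\Hom(\pi,\SL_n)$ is irreducible \cite{RBC}. The determinant map to $\Hom(\pi,\C^*)$ is locally trivial for the \'etale topology, so $\Hom(\pi,\SL_n)$ is reduced too. For a surface with boundary these statements are evident.

By \cite{Pr} and reductivity, the trace functions are all the invariant regular functions, and $\cT(\pi,\SL_n(\C))$ is the quotient of $\cT(\pi,\GL_n(\C))$ by the relations $\det\rho(\ga)=1$. The unitary representations are the real points of a real form, and they include smooth points. They are therefore Zariski dense. So restriction to $\mathrm U(n)$ or $\SU(n)$ is an isomorphism on trace functions.

It remains to prove the standard presentation used in Proposition \ref{forms}.

\begin{lem}\label{presentation}
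For words in the letters $\pm1$, the $F_\Ga$ span $\cT(S,u)$. A linear form on diagrams factors through $\cT(S,u)$ if it is invariant under homotopy relative to the endpoints, is multiplied by $n$ when a small circle is added, and vanishes when an antisymmetrizer on $n+1$ strands is inserted.
\end{lem}

\begin{proof}
For a disc, these are the two fundamental theorems of invariant theory for $\GL_n$.

If $S$ has boundary, cut it into a polygon along arcs $e$. Every irreducible representation occurs in some $V(v)$. By the Peter--Weyl theorem, $\cT(S,u)$ is therefore the sum, over all words $v_e$ on the paired sides, of the spaces of the polygon, modulo the relations which move a morphism $V(v_e)\to V(v'_e)$ from one side to its partner. By the case of the disc, such morphisms are combinations of diagrams. These relations are thus isotopies in $S$.

If $S$ is closed, remove a disc with boundary loop $\mu$. The equations $\rho(\mu)=1$ define a reduced scheme and $G$ is reductive. So restriction of invariants is surjective, and its kernel consists of the functions $\tr\bigl((\rho(\mu)-1)\Phi(\rho)\bigr)$, with $\Phi$ an equivariant regular map to matrices. By the previous case, $\Phi$ is a combination of maps $F_\Ga\cdot\rho(w)$. The kernel is therefore spanned by the functions $F_\Ga\cdot(\tr\rho(\mu w)-\tr\rho(w))$, on which the form vanishes by homotopy invariance in $S$.
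\end{proof}

\end{document}
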